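\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\FPNP}{\mathsf{FP}^{\mathsf{NP}}}
\newcommand{\NTIME}{\mathsf{NTIME}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Trace}{\textsc{Trace}}
\newcommand{\Small}{\textsc{Small}}

\title{An NP-Oracle Construction of Matrices\\ That Are Rigid Against Exponentially Large Changes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is a constant $\delta>0$ with the following property. For all $\gamma,c>0$, a polynomial time algorithm with an $\NP$ oracle outputs, for infinitely many $n$, an $n\times n$ matrix with entries in $[-1,1]$ whose rank cannot be reduced to $n^{1-\gamma}$ by changing $n^{1+\delta}$ entries. The changes may be arbitrary complex numbers of modulus up to $2^{n^c}$. The same holds for $0/1$ matrices and changes of modulus up to $2^{n^{\beta}}$, for some $\beta=\beta(\gamma)>0$. In earlier constructions, either the exponent of the number of changes tends to $1$ with $\gamma$, or the changes must have modulus less than $n$.

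We also construct matrices for which linear circuits of depth $d=o(\log n)$, with constants of modulus up to $2^{n^c}$, need size $n^{1+\Omega(1/d)}$. The bound stays super-linear at logarithmic depth.

The results are unconditional. If they failed, equations between $m\times m$ matrices could be checked in time $m^{2-\Omega(1)}$, and we show that this contradicts the nondeterministic time hierarchy theorem.
\end{abstract}

\section{Introduction}

\subsection{Constructions with an NP oracle}

A family $\{M_n\}$ of rational matrices is in $\FPNP$ if a polynomial time algorithm with an $\NP$ oracle outputs the $n\times n$ matrix $M_n$ on input $1^n$. This is a natural first target for objects, such as rigid matrices, that are abundant but have resisted construction.

Kumar and Volk \cite{KV20} proved that non-rigid matrices, and matrices with small linear circuits, satisfy an equation of polynomial degree. They deduced a conditional construction. If polynomial identity testing is in $\mathsf P$, then either some family of polynomials computable in $\mathsf{PSPACE}$ is hard for constant free circuits, or some $\FPNP$ family of matrices needs linear circuits of size $\Omega(n^2)$.

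Here we give $\FPNP$ constructions that need no assumption and have no second alternative. The parameters are weaker, and the moduli of the scalars are restricted, but only by an exponentially large bound.

\subsection{Rigid matrices}

Call $M$ \emph{$(r,s,\theta)$-rigid} if it is not a sum $L+S$ of complex matrices in which $L$ has rank at most $r$, and $S$ has at most $s$ non-zero entries, each of modulus at most $\theta$. The case $\theta=\infty$ is the notion of Valiant \cite{Val77}, who asked for explicit matrices with $r=\varepsilon n$ and $s=n^{1+\delta}$.

Consider the slightly smaller rank $r=n^{1-\gamma}$. The classical bound $s=\Omega(\frac{n^2}{r}\log\frac nr)$ \cite{Fri93,SSS97} gives $s=n^{1+\gamma+o(1)}$. So does the recent bound $\frac{n^2}{r}2^{\Omega(\sqrt{\log r})}$, which assumes a theorem of an OpenAI preprint on the asymptotic spectrum of tensors (see \cite{Tom26} and the notes cited there). Goldreich and Tal \cite{GT18} reach $n^{1+2\gamma-o(1)}$ in exponential time. The $\FPNP$ constructions over finite fields \cite{AC19,BHPT20} concern ranks $n^{o(1)}$. Spectral arguments give strong bounds when $\theta$ is small \cite{KR98,Lok01,dW06}, but these become trivial for $\theta\ge n$. Thus for $\theta\geq n$ none of these results keeps the exponent of $s$ away from $1$ as $\gamma\to0$. For the Walsh--Hadamard matrix and $\theta=\infty$, Alman and Williams \cite{AW17} showed that this is impossible. Our main theorem achieves it.

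\begin{theorem}\label{thm:rigid}
There is a constant $\delta>0$ such that the following hold for every $\gamma>0$.
\begin{enumerate}
\item[(a)] For some $\beta>0$, there is an $\FPNP$ family of $0/1$ matrices which is $(n^{1-\gamma},n^{1+\delta},2^{n^\beta})$-rigid for infinitely many $n$.
\item[(b)] For every $c>0$, there is an $\FPNP$ family of matrices with entries in $[-1,1]$ which is $(n^{1-\gamma},n^{1+\delta},2^{n^c})$-rigid for infinitely many $n$.
\end{enumerate}
\end{theorem}

Only the modulus of a change is restricted. It may be irrational, transcendental or arbitrarily small. In (b), the running time and the bit length of the entries are polynomials that depend on $\gamma$ and $c$.

The theorem does not settle Valiant's problem, even with an $\NP$ oracle. We do not reach rank $\varepsilon n$, we need $\theta<\infty$, and we prove nothing over finite fields. The proof also does not name $\delta$; see Remark~\ref{rmk:delta}.

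\subsection{Circuits for linear transformations}

A \emph{linear circuit} is a directed acyclic graph with $n$ input nodes, which are sources, $n$ output nodes, and a constant on each edge. It computes the matrix whose $(j,i)$ entry is the sum, over paths from input $i$ to output $j$, of the product of the constants on the path. Its size is the number of edges, and its depth is the length of a longest path.

\begin{theorem}\label{thm:ckt}
There is an absolute constant $C$ such that for every $c>0$, and each choice of $d(n),s(n)$ below, there is an $\FPNP$ family $\{M_n\}$ with entries in $[-1,1]$ with the following property. For infinitely many $n$, every linear circuit over $\mathbb C$ for $M_n$, of depth at most $d(n)$ and with constants of modulus at most $2^{n^c}$, has size greater than $s(n)$.
\begin{enumerate}
\item[(a)] $s(n)=n^{1+1/(Cd(n))}$, where $d(n)=o(\log n)$ is any non-decreasing positive integer function, computable in time $\log^{O(1)}n$, with $d(n^3)\le4d(n)$ for large $n$.
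\item[(b)] $s(n)=n(\log\log n)^{1/4}$ and $d(n)=(\log\log n)^{1/4}\log n$.
\end{enumerate}
\end{theorem}

Determinant arguments give bounds of this kind for small constants \cite{Mor73,Pud00}, but nothing super-linear once constants of modulus $n$ are allowed. For unrestricted constants and fixed $d$, Kumar and Volk \cite{KV19} obtained size $n^{1+1/(2d)}$ in subexponential time. The preprint mentioned above leads to size $n^{1+\Theta(1/d^2)}$ at depth $d$, and $\Omega(n\sqrt{\log n})$ at any depth, for explicit matrices and unrestricted constants \cite{Tom26}. Part (a) has a better dependence on $d$. Part (b) is weaker than the second of these bounds; we include it because it does not depend on that preprint and takes a few more lines.

\subsection{The method and earlier work}

We follow the algorithmic method of Williams \cite{Wil13}, as applied to rigidity by Alman and Chen \cite{AC19}. The witnesses of a hard language can be found with an $\NP$ oracle. If they all had short descriptions that could be checked quickly, the language would be easy. We check descriptions by computing a sum of squares, an idea used in \cite{Wil18,Kun18}. The closest works in method are those of Chukhin, Gajulapalli, Golovnev and Mihajlin \cite{CGGM26} and of Sheshadri \cite{She26}. They treat coefficient arrays of polynomials of higher degree, and Sheshadri obtains lower bounds that charge real scalars by their magnitude. That non-rigid matrices can be multiplied quickly with nondeterminism is observed in \cite{BGGW23}.

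Three steps take us to rank $n^{1-\gamma}$. First, entrywise products destroy low rank, so we express computations by \emph{matrix} products, using progression-free sets as in \cite{CW90}. Second, multiplying the sparse part of a matrix by a low rank factor is too slow when $\delta>\gamma$. We avoid it by applying the non-rigidity assumption to the factors themselves, twice and with different parameters. The two recursions are variants of those in \cite{DGW19} and \cite{VZ25}. Third, numbers with $n^c$ bits cost more than we save. We therefore count real numbers rather than bits, and repeat the speed-up until the saving exceeds the bit length. Repeated compression also appears in \cite{Kor21}.

\subsection{Some basic notions}

Logarithms are to base $2$, and exponents are taken rational. We write $\|M\|$ for the largest modulus of an entry, $\langle X,Y\rangle=\tr X^{T}Y$, and $\|M\|_F^2=\langle M,M\rangle$. The \emph{box} is the set of points with all coordinates in $[-1,1]$.

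Languages are sets of integers $N$, and time is measured in terms of $N$. Throughout, $m$ is the largest power of two with $m\le N$. Nondeterministic algorithms run on a RAM with $O(\log N)$-bit words. We use the following facts.
\begin{itemize}
\item For each integer $\alpha\ge2$, $\NTIME(N^\alpha)\not\subseteq\NTIME(N^{\alpha-1})$. This follows from the hierarchy theorem for unary languages \cite{Zak83} and the simulation of nondeterministic RAMs by Turing machines with polylogarithmic overhead \cite{GS89}.
\item Every permutation of $\{0,1\}^\ell$ is a composition of $2\ell-1$ \emph{layers} in the directions $1,2,\dots,\ell,\dots,2,1$, where a layer in direction $i$ swaps some of the pairs $\{z,z\oplus e_i\}$ \cite{Ben64}. The layers can be found in time $\ell^{O(1)}2^\ell$.
\item In time $m^{1+o(1)}$ one can find a subset of $\{0,\dots,m/2-1\}$ of size $m^{1-o(1)}$ in which $s_1+s_2=2s$ implies $s_1=s_2=s$ \cite{Beh46}.
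\item In an acyclic graph with $s$ edges and depth less than $2^\kappa$, for any $j\le\kappa$, one can find in nearly linear time at most $sj/\kappa$ edges whose removal leaves depth less than $2^{\kappa-j}$ \cite{Val77}.
\end{itemize}

\begin{lemma}\label{lem:family}
Let $\nu>0$. Suppose an $\FPNP$ procedure, on input $1^N$, returns either nothing or a square matrix of order between $N^\nu$ and $N$, and that it returns a matrix for infinitely many $N$. Then some $\FPNP$ family consists, for infinitely many $n$, of matrices returned by the procedure.
\end{lemma}
\begin{proof}
On input $1^n$, run the procedure for all $N\le n^{1/\nu}$. Output the first returned matrix of order $n$, or the zero matrix if there is none.
\end{proof}

\section{A Lower Bound for Checking Matrix Equations}

In this section we prove the statement to which both theorems will be reduced. A \emph{matrix system} is a list of equations in unknown real $m\times m$ matrices, each of the form
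\begin{equation}\label{eq:forms}
X=YZ\qquad\text{or}\qquad X=A_1Y_1B_1+A_2Y_2B_2 .
\end{equation}
Here $A_i,B_i$ are given $0/1$ matrices with at most one $1$ in each row and column, and each $Y_i$ is an unknown or the identity. The system is \emph{solvable} if it has an exact solution with entries of modulus at most $m$. It is \emph{$p$-solvable} if some assignment with entries of modulus at most $2^{p/2}$ satisfies every equation entrywise to within $2^{-p}$.

A \emph{test} is a marked gate $F$ in an arithmetic circuit with real inputs, binary gates $+,\times$, and constants $\pm1,\frac12$. Other powers of two are obtained by repeated squaring. A point $y$ of the box \emph{passes} the test if $|F(y)|\le1$, and \emph{nearly passes} it if $|F(y)|\le2$.

\begin{definition}\label{def:checker}
A \emph{$(\rho,\eta)$-checker} is a nondeterministic algorithm that is given $N$ and a matrix system with $q\le N^{O(1)}$ equations, and runs in time $q\,m^{2-\eta+o(1)}$. It either rejects or prints an arithmetic circuit with tests. The circuit has depth $N^{o(1)}$, and its gates are bounded by $2^{N^{\rho+o(1)}}$ on the box. We require:
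\begin{itemize}
\item \emph{Soundness.} For large $N$, if some point nearly passes all the printed tests, then the system is $\lceil N^\rho\rceil$-solvable.
\item \emph{Completeness.} Let $\mathcal M_N$ be systems computable from $1^N$ in polynomial time. For all large $N$ such that $\mathcal M_N$ is solvable, some run prints tests that are all passed by one point.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:main}
There are no $\eta,c>0$ such that a $(\rho,\eta)$-checker exists for every $\rho\in(c,2c)$.
\end{proposition}

\subsection{Verifiers with real witnesses}

A \emph{scalar system} is a list of equations of the forms $y_ay_b=y_c$, $y_a+y_b=y_c$ and $y_a=1$. An \emph{$\varepsilon$-solution} is a point of the box that satisfies each equation to within $\varepsilon$. We say $L\in\V(\alpha,\rho)$ if there is a nondeterministic algorithm, the \emph{verifier}, that runs in time $O(N^\alpha)$ and rejects or prints a scalar system, such that:
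\begin{itemize}
\item if $N\in L$, some run prints a system with a $0$-solution;
\item if $N\notin L$, no run prints a system with a $2^{-N^\rho}$-solution.
\end{itemize}
We have
\begin{equation}\label{eq:incl}
\NTIME(N^\alpha)\subseteq\V(\alpha,\rho)\subseteq\NTIME(N^{\alpha+2\rho+o(1)}).
\end{equation}
For the first inclusion, print the empty system on acceptance. For the second, guess each variable to $\lceil N^\rho\rceil+2$ binary places and check the equations to within $2^{-\lceil N^\rho\rceil}$.

\begin{lemma}\label{lem:tests}
Consider a circuit with tests, of size $s$ and depth $D\geq1$, whose gates are bounded by $2^R$ on the box, where $R$ is a power of two. In time $O(s+\log R)$ one can print a scalar system with the following properties. If some point passes all tests, it has a $0$-solution. If it has a $2^{-C'DR}$-solution, where $C'$ is an absolute constant, then some point nearly passes all tests.
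\end{lemma}
\begin{proof}
Define variables for $\pm1$ and $\frac12$, and for $\kappa=2^{-R}$ by $\log R$ squarings. For each gate $g$, take a variable $\hat g$ standing for $\kappa g$. Impose $\hat g=\kappa y$ if $g$ is an input or constant $y$, $\hat g=\hat a+\hat b$ if $g=a+b$, and $\kappa\hat g=\hat a\hat b$ if $g=ab$. If $g$ is a test, also impose $\hat g=\kappa z$ with a fresh variable $z$. A passing point gives a $0$-solution.

In an $\varepsilon$-solution, the variable for $\kappa$ has error $O(R\varepsilon)$. Let $y$ be the values of the inputs, and let $e_i$ be the maximum of $|\hat g-\kappa g(y)|$ over gates of depth at most $i$. Then $e_0=O(R\varepsilon)$ and $e_{i+1}\le2^R(2e_i+O(R\varepsilon))$, so $e_D\le2^{O(DR)}\varepsilon$. Every test satisfies $|\kappa g(y)|\le\kappa+e_D+O(R\varepsilon)$, which is at most $2\kappa$ for the stated $\varepsilon$.
\end{proof}

\subsection{From verifiers to matrix systems}

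We first put verifiers in a regular form, by the sorting technique of \cite{GS89}. An \emph{array system} has unknown functions $y_a:\{0,1\}^\ell\to\mathbb R$. Its equations are required at every $z$, and have the forms $y_ay_b=y_c$, $y_a+y_b=y_c$, $y_a=1$, and $y_a(z)=y_b(z\oplus u)$ for a given $u$.

\begin{lemma}\label{lem:array}
Let $L\in\V(\alpha,\rho)$. In time $\log^{O(1)}N$ one can compute an array system with $2^\ell=\Theta(N^\alpha)$ such that the following hold. If $N\in L$, it has an exact solution with values in $[-1,1]$. If $N\notin L$, every real assignment violates some equation by more than $2^{-N^\rho}/N^{O(1)}$.
\end{lemma}
\begin{proof}
Consider an assignment with small error $\varepsilon$. An array with the equation $y\cdot y=y$ is within $2\varepsilon$ of a Boolean array. Equations among such arrays hold exactly after rounding, so we can impose any relation computed by a Boolean circuit of size $\log^{O(1)}N$. An array with the equation $y^2+\bar y^2=1$, for a fresh $\bar y$, is bounded by $1+O(\varepsilon)$.

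Take Boolean arrays $b_1,\dots,b_\ell$ with $b_i(z)+b_i(z\oplus e_i)=1$, and $b_i(z)=b_i(z\oplus e_j)$ for $j\ne i$. They spell $z\oplus z_0$ for some $z_0$. Since array systems are invariant under translation, we may assume they spell $z$. If $z$ has exactly $i$ trailing ones, then $z+1=z\oplus(2^{i+1}-1)$. So $y(z+1)$ is a sum of $\ell$ shifts of $y$, multiplied by mutually exclusive Boolean flags. We can therefore relate consecutive positions. We can also form an arbitrarily permuted copy of a tuple of arrays. For each of the $2\ell-1$ layers, use a Boolean array $f$ with $f(z)=f(z\oplus e_i)$, and put $y'(z)=(1-f(z))y(z)+f(z)y(z\oplus e_i)$.

We may assume that the verifier runs for exactly $2^\ell$ steps, reads and writes one memory cell in each step, and prints each equation in at most three consecutive steps, one variable name per step. Position $z$ holds a record of step $z$. This consists of the time, the registers, the address, the values read and written, the name printed (if any), and a real value $v(z)$, bounded as above. We impose four conditions.
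\begin{enumerate}
\item The first record is the initial state on input $N$, each record follows from the previous one, and the run does not reject.
\item In a copy sorted by address and then by time, each record reads the value written by the preceding record if that has the same address, and reads $0$ otherwise.
\item Each printed equation holds for the values $v$ at the steps that print it.
\item In a copy sorted by variable name, adjacent records with the same name have the same $v$.
\end{enumerate}
Conditional equations are written by multiplying their terms by a Boolean flag. A run together with a $0$-solution of its output satisfies all this, with values in $[-1,1]$. Conversely, an assignment with error $\varepsilon$ describes a genuine run, and values $v$ attached to the same name differ by $O(\ell2^\ell\varepsilon)$. Choosing one value per name and clipping it to $[-1,1]$ gives an $O(\ell2^\ell\varepsilon)$-solution of the printed system.
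\end{proof}

\begin{lemma}\label{lem:matrix}
Let $L\in\V(\alpha,\rho)$ with $\alpha\ge3$, and let $\rho'>\rho$. In time $N^{\alpha-1+o(1)}$ one can list a matrix system with $N^{\alpha-2+o(1)}$ equations. It is solvable if $N\in L$, and for large $N\notin L$ it is not $\lceil N^{\rho'}\rceil$-solvable.
\end{lemma}
\begin{proof}
Start from Lemma~\ref{lem:array}. Index rows and columns by $\mathbb Z_m$. Let $\mathcal B\subseteq\{0,\dots,m/2-1\}$ be a progression-free set whose size is a power of two and is $m^{1-o(1)}$. Let $\Pi$ be the diagonal projection on $\mathcal B$. Split the bits of $z$ as $(z',x,s)$, with $x\in\mathbb Z_m$ and $s\in\mathcal B$. For each array $y$ and each $z'$, take an unknown $Y$ with the equation $Y=Y\Pi$, where $Y[x,s]$ stands for $y(z',x,s)$. There are $N^{\alpha-2+o(1)}$ such unknowns.

Sums and shifts by $u$ are equations of the second form in \eqref{eq:forms}. The all-ones matrix is built from a matrix with a single $1$ in $2\log m$ steps, each adding a cyclically shifted copy. This handles $y=1$.

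For entrywise products, define the shears
\[
(\mathsf RY)[x,s]=Y[x,s-x],\qquad(\mathsf CY)[x,s]=Y[x-s,s].
\]
The map $\mathsf R$ is a composition of $\log m$ steps $Y\mapsto D_0Y+D_1YT^{2^i}$, where $T$ is the cyclic shift and $D_b$ selects the rows whose $i$th bit is $b$. The maps $\mathsf C$ and $\mathsf R^{-1}$ are similar. Put $W=\mathsf R^{-1}\big((\mathsf RY)(\mathsf R\mathsf CZ)\big)$. Then
\[
W[x,w]=\sum_{\substack{s_1,s_2\in\mathcal B\\ s_1+s_2=w}}Y[x,s_1]\,Z[x+s_1-s_2,s_2].
\]
For $s\in\mathcal B$ this gives $W[x,2s]=Y[x,s]Z[x,s]$. Moving column $2s$ to column $s$ and deleting the other columns yields the entrywise product. We use a new unknown for each intermediate matrix.

A solution of the array system in $[-1,1]$ gives a solution with entries at most $m$. Conversely, suppose the matrix system is $p$-solvable with $p=\lceil N^{\rho'}\rceil$. Each array equation is expressed through $O(\log m)$ linear steps and at most one product, so it holds to within $m^{O(1)}2^{p/2}2^{-p}$. For large $N$ this forces $N\in L$.
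\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Suppose the checkers exist, with $\eta\le1$. Let $c<\rho<\rho'<\rho''<2c$ and $\alpha\ge3$. We claim that
\[
\V(\alpha,\rho)\subseteq\V(\alpha-\eta/2,\rho'').
\]
The new verifier lists the system of Lemma~\ref{lem:matrix}, runs the $(\rho',\eta)$-checker, and applies Lemma~\ref{lem:tests} with $R=\Theta(N^{(\rho'+\rho'')/2})$. It takes time $N^{\alpha-\eta+o(1)}$, and $C'DR\le N^{\rho''}$ for large $N$. So it is correct for large $N$, and the other answers are built in.

Take an integer $\alpha\ge5+4c$. Apply the claim finitely many times, with increasing values of $\rho$ in $(c,2c)$, until the time exponent is below $3$. By \eqref{eq:incl}, $\NTIME(N^\alpha)\subseteq\NTIME(N^{3+4c})\subseteq\NTIME(N^{\alpha-1})$, a contradiction.
\end{proof}

\section{Construction of Rigid Matrices}

In this section we prove Theorem~\ref{thm:rigid}. It suffices to find some $\delta$ for each part separately. So assume that (a) fails for every $\delta>0$, or that (b) does. We will build the checkers that Proposition~\ref{prop:main} forbids.

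\subsection{Two descriptions of a matrix}

For constants $c,\sigma,\sigma'>0$ to be chosen, put
\[
B=\lceil m^c\rceil,\quad w=\lceil N^{3c}\rceil,\quad t=m^{1/10},\quad K=2^{\lfloor\sigma\log m\rfloor},\quad t'=m^{\sigma/2},\quad K'=2^{\lfloor\sigma'\log m\rfloor}.
\]
Let $M$ be a rational matrix with $\|M\|\le2^{N^{2c}}$, whose order $n$ is a power of two with $t<n\le m$. A \emph{$(t,K)$-split} of $M$ is a triple of rational matrices $S,U,V$ such that:
\begin{itemize}
\item $\|M-S-UV\|\le2^{-w}$, and $S,U,V$ have entries of modulus at most $2^{2B}\max(1,\|M\|)$;
\item $S$ has at most $t$ non-zero entries in each row and column, and $U,V^T$ are $n\times(n/K)$.
\end{itemize}
A $(t',K')$-split is defined in the same way.

\begin{lemma}\label{lem:split}
There are $c,\sigma,\sigma'>0$, with $K\le t$ and $K'\le t'$, and an $\FPNP$ subroutine that attempts to compute splits of either kind, with the following property. If an $\FPNP$ procedure calls the subroutine on input $1^N$, then for all large $N$ every call succeeds.
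\end{lemma}
\begin{proof}
For $\tau\in(0,1)$, let $\gamma\le1/4$ be a value for which the theorem fails with $\delta=\tau/4$, and put $\sigma(\tau)=\tau\gamma/2$. Let $\sigma=\sigma(1/10)$ and $\sigma'=\sigma(\sigma/2)$. In case (b), take $c$ large enough to witness both failures. In case (a), the failures hold for every $\beta$, and we take $c=\beta=\sigma'/10$. Now fix $\tau\in\{1/10,\sigma/2\}$ with its $\gamma,\delta$, and let $M$ have order $n>m^\tau$.

Write $M$, up to error $2^{-w-1}$, as a sum of $J$ terms $\pm2^eM_e$, where the factors $2^e$ add up to at most $8\max(1,\|M\|)$. In case (b) we use one term, with $\|M_e\|\le1$. In case (a) we use the binary digits of the positive and negative entries, so that each $M_e$ is a $0/1$ matrix and $J\le N^{4c}$. In both cases $J\le m^{\sigma(\tau)/2}$ for large $N$.

Suppose $M_e$ is not $(n^{1-\gamma},n^{1+\delta},2^{n^c})$-rigid. Take real parts, and choose an orthonormal basis for the column space of the low rank part. This gives $M_e=S+UV$ over $\mathbb R$, with inner dimension at most $2n^{1-\gamma}$, at most $n^{1+\delta}$ non-zero entries in $S$, and all entries bounded by $2n2^B$. After rounding, the same holds up to error $2^{-2w}$ with dyadic entries of polynomial length. The subroutine searches for such a triple with the $\NP$ oracle. If the search fails, then $M_e$ is rigid. By Lemma~\ref{lem:family} and the choice of parameters, this happens for only finitely many $N$.

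Add up the $J$ decompositions. Move each row and column of the sparse part that has more than $m^\tau$ non-zero entries into the product. The inner dimension is now at most
\[
2Jn^{1-\gamma}+2Jn^{1+\delta}m^{-\tau}\le4Jn\,m^{-2\sigma(\tau)}\le n\,m^{-\sigma(\tau)}
\]
for large $N$, and we pad with zeros. The bounds on the entries and the error follow from those above.
\end{proof}

From now on, implied constants may depend on $c,\sigma,\sigma'$.

\begin{lemma}\label{lem:desc}
Let $M$ be a rational matrix with $\|M\|\le2^{O(B)}$, whose order $n\le m$ is a power of two. Using polynomially many splits, one can compute in polynomial time each of the following, with all scalars bounded by $2^{O(B)}$ and with entrywise error $2^{-w+O(B)}$.
\begin{enumerate}
\item If $n=m$, an expression $M\approx S+PCQ^T$. Here $S$ has at most $t$ non-zero entries in each row and column, and $P,Q$ have $O(m/K)$ columns and $O(t)$ non-zero entries in each row.
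\item A linear circuit for $M$ of constant depth and size $O(nt')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both recursions below have constantly many levels. So all scalars stay bounded by $2^{O(B)}$, and the errors of the splits are amplified by at most $2^{O(B)}$. We omit the errors from the notation.

For the first item, we show that an $n\times(n/K)$ matrix $U$ with $n/K^h\le t$, $h\geq 1$, can be written as $PC$, where $P$ has at most $hn/K$ columns and at most $ht$ non-zero entries per row. If $n/K\le t$, take $P=U$ and $C=I$. Otherwise, cut $U$ into $K$ square blocks $U_1,\dots,U_K$, and take $(t,K)$-splits $U_j=S_j+U_j'V_j'$. By induction $U_j'=P_jC_j$, where $P_j$ has at most $(h-1)n/K^2$ columns and at most $(h-1)t$ non-zero entries per row. Then
\[
U=\begin{pmatrix}S_1&P_1&&\\ \vdots&&\ddots&\\ S_K&&&P_K\end{pmatrix}
\begin{pmatrix}I\\ C_1V_1'\\ \vdots\\ C_KV_K'\end{pmatrix}
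\]
has the required form. Now split $M=S+UV$, and apply this to $U$ and $V^T$ with $h=O(1)$. If $U=PC_1$ and $V^T=QC_2$, take $C=C_1C_2^T$.

For the second item, use the trivial circuit if $n\le t'$. Otherwise take a $(t',K')$-split. Each of $U,V$ consists of $K'$ square blocks of order $n/K'$, which we compute recursively. The size satisfies $s(n)\le O(nt')+2K's(n/K')$, so $s(n)=O(nt')$.
\end{proof}

\subsection{A checker for non-rigid matrices}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $\rho\in(c,2c)$ and $p=\lceil N^\rho\rceil$, so that $B=o(p)$ and $p=o(w)$. We describe a $(\rho,\sigma)$-checker.

For each unknown $X$, guess sparsity patterns for an expression $X=S_X+P_XC_XQ_X^T$ as in Lemma~\ref{lem:desc}(1). Each permitted entry is a fresh input variable, multiplied by a power of two $2^{O(B)}$ that is at least the bound in the lemma. Every point of the box thus defines matrices with entries at most $2^{O(B)}\le2^{p/2}$.

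Consider an equation $X=YZ$, and let $E=X-YZ$. We have
\[
YZ=S_YS_Z+(S_YP_Z)C_ZQ_Z^T+P_YC_Y(S_Z^TQ_Y)^T+P_Y(C_YG_0C_Z)Q_Z^T,\qquad G_0=Q_Y^TP_Z .
\]
Hence $E=S_E+P_EC_EQ_E^T$, where $S_E,P_E,Q_E$ have $O(t^2)$ non-zero entries per row, and
\[
C_E=\operatorname{diag}(C_X,\,-C_Z,\,-C_Y,\,-C_YG_0C_Z)
\]
has order $O(m/K)$. The second kind of equation in \eqref{eq:forms} gives an expression of the same shape, with no product inside $C_E$. With $G_1=P_E^TP_E$ and $G_2=Q_E^TQ_E$,
\begin{equation}\label{eq:norm}
\|E\|_F^2=\|S_E\|_F^2+2\langle P_E^TS_EQ_E,\,C_E\rangle+\langle G_1C_E,\,C_EG_2\rangle .
\end{equation}

The matrices $S_E,P_E,Q_E,G_0,G_1,G_2$ and $P_E^TS_EQ_E$ are computed by expanding the sparse products, with $O(mt^6)$ gates. What remains is a constant number of entrywise operations and four dense products:
\[
G_0\cdot C_Z,\qquad C_Y\cdot(G_0C_Z),\qquad G_1\cdot C_E,\qquad G_2\cdot C_E^T=(C_EG_2)^T.
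\]
Pad these to a common order $n=O(m/K)$ that is a power of two. For each left factor $G\in\{G_0,C_Y,G_1,G_2\}$, guess the graph of a linear circuit as in Lemma~\ref{lem:desc}(2), again with scaled fresh variables as its constants. Let $\tilde G$ be the matrix it computes. Evaluate the circuit on the $n$ unit vectors, and add the tests $2^{3p}(\tilde G-G)[i,j]$ for all $i,j$. Then evaluate it on the $n$ columns of the right factor, and use the result in place of the product. This takes $O(n^2t')$ gates. Let $\Phi$ be the resulting value of the right side of \eqref{eq:norm}, and add the test $2^{2p+2}\Phi$.

The time per equation is $(mt^6+m^2t'/K^2)m^{o(1)}\le m^{2-\sigma+o(1)}$, as $mt^6=m^{1.6}$ and $\sigma\leq 1/80$. With balanced sums the depth is $O(\log N)$, and all gates are bounded by $2^{O(p)}$.

\emph{Soundness.} At a point that nearly passes all tests, $\|\tilde G-G\|\le2^{1-3p}$ for each $G$. So $\Phi$ is within $2^{-3p+O(B)}$ of $\|E\|_F^2$. Also $|\Phi|\le2^{-2p-1}$, and therefore $\|E\|\le\|E\|_F\le2^{-p}$. The system is $p$-solvable.

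\emph{Completeness.} Consider the following $\FPNP$ procedure. It computes $\mathcal M_N$, and searches for dyadic matrices with entries at most $m$ that satisfy the equations to within $2^{-w}$. These exist if $\mathcal M_N$ is solvable. It applies Lemma~\ref{lem:desc}(1) to each of them, computes the resulting matrices $G$, and applies Lemma~\ref{lem:desc}(2) to those. By Lemma~\ref{lem:split}, it succeeds for all large $N$. Its output specifies a run and a point of the box at which $\|E\|$, $\|\tilde G-G\|$ and $|\Phi|$ are all at most $2^{-w+O(B)}$. This point passes all tests.

The checker exists for every $\rho\in(c,2c)$, contrary to Proposition~\ref{prop:main}.
\end{proof}

\begin{remark}\label{rmk:delta}
The proof uses just two values of $\delta$. For each part of the theorem, either $\delta=1/40$ works, or it fails for some $\gamma_0\le1/4$, and then $\delta=\gamma_0/160$ works for all $\gamma$.
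\end{remark}

\begin{remark}
Tile an $n\times n$ matrix with copies of a matrix of order $k$ from Theorem~\ref{thm:rigid}, with $\gamma\le\delta/2$. Every tile must be changed, so reaching rank $r=k^{1-\gamma}$ takes more than $n^2/r^{1-\delta/2}$ changes of the modulus permitted for order $k$. Thus the polynomial gain over $n^2/r$ extends to smaller polynomial ranks.
\end{remark}

\section{Lower Bounds for Linear Circuits}

In this section we prove Theorem~\ref{thm:ckt}. Suppose it fails for some $c$, with a constant $C\ge400$ fixed below. The checker now computes $\|E\|_F^2=\tr E^TE$ by a recursion, which replaces one trace of order $n$ by at most $K^{1.6}$ traces of order $n/K$.

In case (a), put $D=d(m)$ and $g=m^{4/(CD)}$. In case (b), put $g=(\log\log m)^{1/4}$ and $D=g\log m$. In both cases $g\to\infty$ and, for large $m$, $g\le m^{1/100}$. Moreover $s(n)\le gn$ and $d(n)\le D$ whenever $m^{1/3}\le n\le m$. Let $K$ be the power of two with $g^2\le K<2g^2$, and put
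\[
B=\lceil m^c\rceil,\qquad w=\lceil N^{3c}\rceil,\qquad H=2^{(\log m)^4},\qquad\Lambda=H\cdot2^{B(\lfloor D\rfloor+1)} .
\]
For large $m$, every graph below has at most $H$ paths.

\subsection{Descriptions by small circuits}

A \emph{description} of order $n$ is a linear circuit with at most $C_0gn$ nodes and edges, depth at most $D+1$, and constants in $[-1,1]$, where $C_0$ is a large absolute constant. It \emph{represents} $\Lambda$ times the matrix it computes.

\begin{lemma}\label{lem:request}
Suppose an $\FPNP$ procedure, on input $1^N$, asks for descriptions of rational matrices $M$ with $\|M\|\le H$ and order between $m^{1/3}$ and $m$. For all large $N$, each request can be answered, using the $\NP$ oracle, by a description with dyadic constants that represents $M$ to within $2^{-w}$.
\end{lemma}
\begin{proof}
Suppose $M/H$ has a circuit within the bounds of the theorem. Separating real and imaginary parts makes it real, at a constant factor in size. Let $\lambda(v)$ be the length of a longest path ending at $v$. Attach new output nodes, and give them $\lambda=\lfloor D\rfloor+1$. Multiply the constant on each edge $u\to v$ by $2^{-B(\lambda(v)-\lambda(u))}$. The result is a description that represents $M$, and we round its constants. So if the oracle finds no answer, then $M/H$ is a matrix as in the theorem. By Lemma~\ref{lem:family}, this happens for only finitely many $N$.
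\end{proof}

Each matrix $E$ below is a signed sum of at most four products of at most three factors. A factor is computed by a description, or has at most one non-zero entry per row, lying in $[-1,1]$. Circuits for sums, products and transposes are obtained by wiring circuits together and reversing edges. Hence $E^TE$ has a circuit with at most $C_1gn$ nodes and edges, depth at most $C_1D$, and constants in $[-1,1]$, where $C_1\geq C_0$ is absolute. Call such circuits \emph{admissible}. Descriptions are admissible too. We fix $C=\max(400,64C_1)$.

\begin{lemma}\label{lem:cut}
In an admissible circuit of order $n\le m$, one can find in nearly linear time a set $R$ of at most $n/K$ nodes such that at most $2m^{1/4}$ paths avoiding $R$ end at any given node.
\end{lemma}
\begin{proof}
Put in $R$ the nodes of in-degree greater than $g^4$. There are at most $C_1n/g^3\le n/(2K)$ of them. In case (a), the number of remaining paths to a node is at most $2g^{4C_1D}\le2m^{1/4}$. In case (b), apply Valiant's lemma with $\kappa=\lceil\log(C_1D+1)\rceil\ge g^4$ and $j=O(\log g)$, to reduce the depth below $\log m/(16\log g)$. This removes $O(n\log g/g^3)\le n/(2K)$ edges, whose heads we add to $R$. The same count now applies.
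\end{proof}

\begin{lemma}\label{lem:route}
Let $k\geq 2$ and $r$ be powers of two. A $kr\times kr$ matrix $F$ whose rows are unit coordinate vectors is a product of $O(\log k)$ such matrices, each with at most two non-zero $r\times r$ blocks in every block row.
\end{lemma}
\begin{proof}
Write $F=PF_0P'$, where $P,P'$ are permutation matrices and the position of the $1$ in $F_0$ advances by $0$ or $1$ from each row to the next. Then $F_0$ has the required form. Decompose $P$ and $P'$ into layers, using the $\log k$ bits of the block index as the outer directions. Each outer layer has the required form, and the inner layers multiply to a block diagonal matrix.
\end{proof}

\subsection{A checker for small circuits}

We define two mutually recursive procedures. They act on circuits whose constants are input variables or fixed numbers, and we identify a circuit with its matrix.
\begin{itemize}
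\item $\Trace(\Gamma,p)$, for an admissible $\Gamma$, prints tests and returns a gate $\theta$. At any point that nearly passes these tests, $|\theta-\tr\Gamma|\le2^{-p}$.
\item $\Small(E,p)$ computes $\theta=\Trace(E^TE,2p+3)$ and adds the test $2^{2p+2}\theta$.
\end{itemize}
If the tests of $\Small(E,p)$ are nearly passed, then $\|E\|_F^2\le2^{-2p-1}+2^{-2p-3}$, so $\|E\|_F\le2^{-p}$. If the tests of the inner call are passed and $\|E\|_F\le2^{-p-2}$, then the added test is passed as well.

Let $\Gamma$ have order $n$. If $n\le\sqrt m$, then $\Trace$ evaluates $\Gamma$ on all unit vectors and returns the exact trace, using $O(gn^2)$ gates. Otherwise it does the following, with $r=n/K$ and $p'=p+\log(\Lambda H^2)$.

\paragraph{Step 1: cut.} Find $R$ by Lemma~\ref{lem:cut}. By enumeration, compute the total weight $\theta_0$ of the paths that avoid $R$ and lead from an input to the output with the same index. Build a circuit $\Gamma'$ from two copies of $\Gamma$, deleting the edges that leave $R$ in the second copy. Join output $i$ of the first copy to input $i$ of the second. For each $v\in R$, add a new input joined to $v$ in the first copy, and a new output joined from $v$ in the second. New edges have constant $1$. Pad with isolated nodes so that $\Gamma'$ has order $r$. Splitting each path of $\Gamma$ at its first node in $R$ shows that
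\[
\tr\Gamma=\theta_0+\tr\Gamma' .
\]

\paragraph{Step 2: write block equations.} Make all in-degrees of $\Gamma'$ at most $2$ by inserting binary trees. Pad to $kr$ nodes, where $k=O(gK)$ is a power of two, with the inputs as the first block of $r$ nodes and the outputs as the second. The weighted adjacency matrix is $G=D_1F_1+D_2F_2$, where the $D_i$ are diagonal and the $F_i$ are as in Lemma~\ref{lem:route}. Let $J$ be the $kr\times r$ matrix with the identity as its first block and zeros elsewhere. The matrix $Y=(I-G)^{-1}J$ is the unique solution of
\begin{equation}\label{eq:tableau}
Y=J+D_1F_1Y+D_2F_2Y ,
\end{equation}
and its second block is the matrix of $\Gamma'$. Factor $F_1,F_2$ by Lemma~\ref{lem:route}, and introduce an unknown for each partial product applied to $Y$. Read block by block, \eqref{eq:tableau} becomes $O(k\log k)$ equations, with at most four terms each, in $O(k\log k)$ unknown $r\times r$ blocks. The true blocks have entries at most $H$.

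\paragraph{Step 3: recurse.} Guess the graph of a description for each unknown block, with fresh variables as its constants. For each block equation, let $E$ be the difference of its sides divided by $\Lambda$, and call $\Small(E,p')$. Return $\theta=\theta_0+\Lambda\cdot\Trace(\Gamma_2,p')$, where $\Gamma_2$ is the description of the second block of $Y$.

\medskip
We verify the guarantee of $\Trace$ by induction on $n$. If all tests are nearly passed, each block equation holds to within $\Lambda2^{-p'}$. Errors add along the factors of $F_i$, so \eqref{eq:tableau} holds to within $O(\log k)\Lambda2^{-p'}$. The absolute row sums of $(I-G)^{-1}$ are at most $H$. Therefore
\[
|\theta-\tr\Gamma|\le\big(O(rH\log k)+1\big)\Lambda2^{-p'}\le2^{-p}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:ckt}]
Let $\rho\in(c,2c)$ and $p=\lceil N^\rho\rceil$. The checker guesses a description for each unknown of the matrix system. The represented entries are at most $\Lambda H\le2^{p/2}$. For each equation, let $E$ be the difference of its sides divided by $\Lambda^2$ for a product, or by $\Lambda$ for a linear equation. The checker calls $\Small(E,p+2\log\Lambda)$. Soundness was shown above.

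A call to $\Trace$ makes $O(k\log k)=O(K^{3/2}\log K)\le K^{1.6}$ further calls. So one equation leads to at most $(m/n)^{1.6}$ calls of order $n$. Apart from its subcalls, a call of order $n>\sqrt m$ takes time $n\,m^{1/4+o(1)}$, and a call of order $n\le\sqrt m$ takes time $gn^2m^{o(1)}$. The time per equation is thus at most $m^{1.81+o(1)}$.

There are $O(\log m/\log K)=o(\log m)$ levels. Each at most doubles the precision parameter and adds $O(\log\Lambda)=N^{c+o(1)}$ to it. So all precision parameters are at most $N^{\rho+o(1)}=o(w)$. The printed circuit has depth $\log^{O(1)}N$, and its gates are bounded by $2^{N^{\rho+o(1)}}$.

For completeness, an $\FPNP$ procedure finds a dyadic solution of $\mathcal M_N$ with entries at most $m$ and error $2^{-w}$, and requests descriptions of its matrices. It then follows the recursion. In each call it knows the constants of $\Gamma$, so it computes the true blocks of Step 2 and requests descriptions of them. All these matrices have order at least $\sqrt m/K\ge m^{1/3}$, so by Lemma~\ref{lem:request} it succeeds for all large $N$. Every matrix $E$ given to $\Small$ then has $\|E\|_F\le m^{O(1)}2^{-w}$. By induction from the bottom level, all tests are passed.

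We have built a $(\rho,1/10)$-checker for every $\rho\in(c,2c)$, contrary to Proposition~\ref{prop:main}.
\end{proof}

\end{document}
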